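# Second-order energy and selection of the condensate for rotating Bose gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb and Seiringer proved that the ground state energy of a rotating Bose gas in the Gross–Pitaevskii (GP) limit is $Ne+o(N)$, where $e$ is the GP minimum. With no additional hypothesis, we determine this energy up to $o(1)$. The correction is the minimum of a renormalized Bogoliubov energy over all GP minimizers, and ground states condense only into the minimizers that attain it. Hard cores are allowed. The GP minimizers need not be unique, isolated or non-degenerate.

## 1. Known results and the theorem

On $L^2_{\rm sym}(\mathbb R^{3N})$ consider the quadratic form
$$H_N=\sum_jh_j+\sum_{i<j}N^2w(N(x_i-x_j)),\qquad h=(-i\nabla+A)^2+V,$$
with ground state energy $E_N$. We use the hypotheses of [NRS], which include those of [LS]:

* $A\in L^3_{\rm loc}$ grows at most exponentially.
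* $0\le V\in L^1_{\rm loc}$, and $V(x)\to\infty$ as $|x|\to\infty$.
* $w:\mathbb R^3\to[0,\infty]$ is radial and vanishes for $|x|>r_0$.

Adding a constant, we assume $V\ge1$. The scattering length $\mathfrak a$, assumed positive, is given by $8\pi\mathfrak a=\inf_{u\in\dot H^1}\int (2|\nabla u|^2+w|1-u|^2)$. Put
$$g=4\pi\mathfrak a,\qquad R=h^{-1},\qquad \|u\|_h=\|h^{1/2}u\|,\qquad \mathcal E(u)=\|u\|_h^2+g\int|u|^4 .$$
On tensor products, $\|\cdot\|_h$ refers to $h$ acting on the first factor. Let $e$ be the minimum of $\mathcal E$ on the unit sphere of $L^2$, and $\mathcal M$ the set of minimizers.

A sequence of normalized states has *limit measure* $\pi$ if, for every $j$, its $j$-particle density matrices converge in trace norm to $\int|u^{\otimes j}\rangle\langle u^{\otimes j}|\,d\pi(u)$. It *condenses on* $\varphi$ if one can take $\pi=\delta_\varphi$.

### Previous results

For rotating gases, the best general result known to me is that of Lieb and Seiringer [LS], building on [LSY, S]. We use it in the form given by Nam, Rougerie and Seiringer.

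**Theorem A** ([LS]; [NRS, Theorem 1.1]). *One has $E_N=Ne+o(N)$. Every sequence of states with energy $Ne+o(N)$ has a subsequence with a limit measure supported in $\mathcal M$.*

More is known without rotation.

* For $A=0$ and integrable $w$, under further regularity assumptions, the error is $O(1)$ [NNRT, BSS1]. The constant term was computed on the torus in [BBCS] and in traps in [BSS2]. See also [NT, RT] for the excitation spectrum, and [COSS] for the third order on the torus.
* For hard spheres, a second-order upper bound on the torus is in [BCOPS]. The Lee–Huang–Yang formula in the thermodynamic limit is in [FS, BBCOS].
* In the mean-field regime, the second-order results [LNSS, NS, BS] assume that the Hessian is non-degenerate modulo symmetries.

### The second-order energy

For a normalized $\varphi$ write
$$\rho=|\varphi|^2,\qquad p=|\varphi\rangle\langle\varphi|,\qquad q=1-p,\qquad \mu=\|\varphi\|_h^2+2g\int\rho^2 .$$
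Let $\mathcal F_\varphi$ be the Fock space over $\varphi^\perp$, regarded as a subspace of the Fock space $\mathcal F$ over $L^2(\mathbb R^3)$. Let $\mathcal N$ be the number operator. For $\varphi\in\mathcal M$ and $\Phi\in\mathcal F_\varphi\cap D(\mathcal N^{1/2})$, define two elements of $L^2\otimes\mathcal F$ by
$$(\mathbf a\Phi)(x)=a_x\Phi,\qquad(\mathbf b\Phi)(x)=g\,a^*\big(q[R(x,\cdot)\varphi^2]\big)\Phi .$$
Let $\overline R$ be the operator with the complex conjugate kernel, and set
$$\mathbb H_\varphi(\Phi)=\|(\mathbf a+\mathbf b)\Phi\|_h^2+\big\langle\Phi,d\Gamma\big(4g\rho-\mu-g^2\varphi^2\overline R\,\overline\varphi^2\big)\Phi\big\rangle\in(-\infty,\infty].$$
Let $\delta_{s,y}$ be the uniform probability density on the ball of radius $s$ about $y$. The limit
$$\vartheta(\varphi)=\lim_{s\to0}\int\rho(y)\Big[\langle\delta_{s,y}\varphi,R\,\delta_{s,y}\varphi\rangle-\frac{3\rho(y)}{10\pi s}\Big]dy$$
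exists by Lemma 2 below. Define
$$e_2(\varphi)=\inf_{\|\Phi\|=1}\mathbb H_\varphi(\Phi)+c(\varphi),\qquad c(\varphi)=-g\int\rho^2+g^2\langle\rho\varphi,R\rho\varphi\rangle-g^2\vartheta(\varphi).$$
This depends on $w$ only through $\mathfrak a$, and it does not depend on the phase of $\varphi$.

For orientation only, a formal expansion of the square shows that $\mathbb H_\varphi+c(\varphi)$ is Bogoliubov's Hamiltonian with the Lee–Huang–Yang counterterm:
$$d\Gamma(h+4g\rho-\mu)+g\int(\varphi^2a_x^*a_x^*+{\rm h.c.})+g^2\int\rho^2\int\frac{dk}{(2\pi)^3k^2}-g\int\rho^2 .$$

**Theorem 1.** *Under the hypotheses above, $e_2$ is finite and lower semicontinuous on the compact set $\mathcal M$, and the following hold.*

1. *As $N\to\infty$,*
$$\boxed{E_N=Ne+\min_{\varphi\in\mathcal M}e_2(\varphi)+o(1).}$$
2. *If $\Psi_N$ has energy $Ne+O(1)$ and limit measure $\pi$, then*
$$\liminf_{N\to\infty}\big(\langle\Psi_N,H_N\Psi_N\rangle-Ne\big)\ge\int e_2\,d\pi .$$
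*For every $\varphi\in\mathcal M$, some sequence condensing on $\varphi$ has energy $Ne+e_2(\varphi)+o(1)$.*
3. *Every limit measure of ground states, or of states with energy $E_N+o(1)$, is supported in the set where $e_2$ is minimal.*

To my knowledge, even the error bound $O(1)$ is new for rotating gases. For hard cores in a trap, part 1 is new also when $A=0$. We do not obtain a rate for the $o(1)$, and we do not treat the excitation spectrum.

**Method and credit.** Following Dyson [Dy], we let one particle scatter off the others. We complete squares in the spirit of [BFS, FS, BBCO], and we use the excitation map of [LNSS].

The main new tool is a measurement of the condensate that commutes with the interaction (Section 4). It replaces the localization of large matrices of [LSo], and its cost is uniform in the height of $w$. Degenerate minimizers are then handled as in Melin's inequality. For Toeplitz operators on finite-dimensional phase spaces, the corresponding selection principle is due to Deleporte [De]. The upper bound uses linear combinations of Jastrow states.

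## 2. Preliminaries

We write $n=N-1$, $F_y=F(\cdot-y)$, and $\langle\,\cdot\,\rangle$ for expectations. All statements about sequences also apply to subsequences of the integers.

### 2.1 One-body facts

Let $\mathcal Q$ be the form domain of $h$, and $\mathcal Du=((\nabla+iA)u,\sqrt Vu)$, so that $\|u\|_h=\|\mathcal Du\|$. By the diamagnetic inequality, $R$ is compact and
$$|R(x,y)|\le\frac{e^{-|x-y|}}{4\pi|x-y|},\qquad|\cdot-y|^{-2}\le4h,\qquad\mathcal Q\subset L^6,\qquad D(h)\subset L^\infty. \tag{1}$$
In particular, $R$ composed with multiplication by $u\in L^2$ has Hilbert–Schmidt norm at most $C\|u\|$.

Each $\varphi\in\mathcal M$ satisfies $(h+2g\rho)\varphi=\mu\varphi$, with $\mu\le2e$. Suppose that $\varphi_j$ is bounded in $\mathcal Q$ and that $\varphi_j$ and $(h+2g|\varphi_j|^2)\varphi_j$ converge in $L^2$. By (1), $\varphi_j$ is bounded in $D(h)$ and in $L^\infty$, so it converges in $D(h)$. Thus $\mathcal M$ is compact in $D(h)$.

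For normalized $\varphi$ in a bounded subset of $D(h)$, and small $\eta\perp\varphi$,
$$\mathcal E\big(\sqrt{1-\|\eta\|^2}\,\varphi+\eta\big)=\mathcal E(\varphi)+2\operatorname{Re}\langle q(h+2g\rho)\varphi,\eta\rangle+{\rm Hess}_\varphi(\eta)+O(\|\eta\|_h^3), \tag{2}$$
where ${\rm Hess}_\varphi(\eta)=\langle\eta,(h+4g\rho-\mu)\eta\rangle+2g\operatorname{Re}\int\varphi^2\overline\eta^2$.

### 2.2 Reduction to bounded potentials

Fix $N$. If $M$ is large enough, every state with energy $E\le N^2$ for the potential $\min(w,M)$ lies within $1/N$ of a state whose energy for $w$ is at most $E+1/N$. Indeed, a sequence of counterexamples with $M\to\infty$ would have an $L^2$-convergent subsequence. Lower semicontinuity and monotone convergence would then give a contradiction. Similarly, by weak compactness in $\dot H^1$, the scattering length of $\min(w,M)$ tends to $\mathfrak a$.

Choose $M=M_N$ with the above property and with scattering length within $N^{-2}$ of $\mathfrak a$. Theorem A holds for these truncated Hamiltonians, and it suffices to prove Theorem 1 for them. From now on $H=H_N$ has the bounded pair potential $v=N^2\min(w(N\cdot),M_N)$. **No constant below depends on $M_N$.**

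Let $0\le f\le1$ solve $-2\Delta f+vf=0$ with $f(\infty)=1$, and put $G=Nvf/2$. Then $G\ge0$ is radial and supported in $|x|\le r_0/N$, and
$$\int G=g+O(N^{-2}),\qquad N(1-f)=(-\Delta)^{-1}G .$$
Fix a smooth radial cutoff $0\le\chi\le1$, equal to one near $0$ and supported in $|x|\le\ell$. Put $k=\chi\,(-\Delta)^{-1}G$. By Newton's theorem,
$$0\le k\le\min(N,C/|x|),\qquad|\nabla k|\le C_\ell|x|^{-2},\qquad-\Delta k=G-W. \tag{3}$$
Here $W$ is supported in $|x|\le\ell$ and converges uniformly, and $k\to k_\infty=\mathfrak a\chi/|x|$ in $L^r$ for $r<3$.

If $\varphi_N\to\varphi$ in $D(h)$, then $\rho_N=|\varphi_N|^2\to\rho$ in $H^1\cap L^\infty$. We have $N|\widehat G(\zeta)-g|\le C|\zeta|\min(|\zeta|/N,1)+C/N$. Dominated convergence therefore gives
$$N\|G*\rho_N-g\rho_N\|_2\to0. \tag{4}$$

### 2.3 The self-energy

For $u\in D(h)$ put
$$t_u(y)=R(G_yu),\qquad d_u(y)=t_u(y)-k_yu,\qquad\mathfrak s_u(y)=\|t_u(y)\|_h^2-\big((Gk)*|u|^2\big)(y).$$
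By (1) and Newton's theorem,
$$|\langle t_u(y),t_{u'}(y')\rangle_h|\le C\|u\|_\infty\|u'\|_\infty\min(N,|y-y'|^{-1}). \tag{5}$$

**Lemma 2.** *Let $u_N\to u$ in $D(h)$. Then $d_{u_N}$ converges in $L^2\cap L^{5/2}(\mathbb R^3;\mathcal Q)$. For every $\varepsilon>0$, one has $|\mathfrak s_{u_N}|\le\varepsilon h+C_\varepsilon$ as forms, uniformly in $N$. If $u=\varphi\in\mathcal M$, then $\vartheta(\varphi)$ exists and $\int|u_N|^2\mathfrak s_{u_N}\to g^2\vartheta(\varphi)$.*

*Proof.* For $z\in\mathcal Q$, integration by parts gives
$$\langle z,k_yu\rangle_h=\langle z,(G-W)_yu-k_yhu\rangle+2\langle\mathcal Dz,k_y\mathcal Du\rangle,$$
$$\|k_yu\|_h^2=\int k_y(G-W)_y|u|^2+\int k_y^2|\mathcal Du|^2 .$$
Hence
$$\langle z,d_u(y)\rangle_h=\langle z,W_yu+k_yhu\rangle-2\langle\mathcal Dz,k_y\mathcal Du\rangle,$$
$$\mathfrak s_u=\|d_u\|_h^2+(kW)*|u|^2-k^2*|\mathcal Du|^2 .$$
With $\mathfrak e_u=|u|^2+|hu|^2+|\mathcal Du|^2\in L^1$, it follows that
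$$\|d_u\|_h^2+|\mathfrak s_u|\le C(k^2+W^2)*\mathfrak e_u .$$
Apply the same estimates to differences and use Young's inequality. This shows that $d_{u_N}$ converges as claimed and that $\mathfrak s_{u_N}$ converges in $L^1$. The limits depend only on $u$, $g$ and $\chi$.

For the form bound, split $\mathfrak e_{u_N}$ into a uniformly bounded part and a part that is uniformly small in $L^1$. Apply Hardy's inequality to the latter.

The computation also applies to $G=g\delta_{s,0}$ as $s\to0$, and gives the same limit. In that case $\int Gk=3g^2/(10\pi s)$, and
$$\Big(\int Gk\Big)\int\rho^2-\int\rho\,\big((Gk)*\rho\big)=\tfrac12\int (Gk)(y)\|\rho-\rho_y\|_2^2\,dy=O(s).$$
This identifies the limit. ∎

### 2.4 Excitations

Fix a normalized $\varphi$. Let $U$ be the unitary map of [LNSS] from the $m$-particle space onto the part $\mathcal N\le m$ of $\mathcal F_\varphi$:
$$U:\ \sum_j\varphi^{\otimes(m-j)}\otimes_s\Phi_j\longmapsto(\Phi_j)_j .$$
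It carries $\sum_jq_j$, which we also call $\mathcal N$, to the number operator.

For an $N$-particle vector $\Psi(x,x_2,\dots,x_N)$ write $\Psi=\varphi(x)\alpha+\xi$, with $\xi=q_1\Psi$, and put $\Phi=U\Psi$. Letting $U$ act on the last $n$ variables, we have
$$U\alpha=(1-\mathcal N/N)^{1/2}\Phi,\qquad U\sqrt N\xi=\mathbf a\Phi .$$

Let $t$ be a function on $\mathbb R^3$ with values in a Hilbert space, with components $t_i$ in an orthonormal basis $(\epsilon_i)$. Put
$$\tilde t=t-\int\rho t,\qquad\nu(t)=N^{-1/2}\sum_{j\ge2}\tilde t(x_j),\qquad\sigma(t)=\sum_i\epsilon_i\otimes\big[a^*(qt_i\varphi)+a(q\overline{t_i}\varphi)\big].$$
Then $\|\sigma(t)\Phi\|\le2\|t\|_{L^2(\rho)}\|(\mathcal N+1)^{1/2}\Phi\|$. If $\sigma^\pm$ denote the creation and annihilation parts of $\sigma$, then
$$U\nu(t)U^*=\sigma^+(t)\sqrt{\tfrac{n-\mathcal N}N}+\sqrt{\tfrac{n-\mathcal N}N}\,\sigma^-(t)+N^{-1/2}d\Gamma(q\tilde tq).$$
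So $U\nu(t)\alpha=\sigma_N(t)\Phi$ for an operator $\sigma_N(t)$ that changes $\mathcal N$ by at most one and satisfies
$$\begin{aligned}\|\sigma_N(t)\Phi\|&\le4\|t\|_\infty\|(\mathcal N+1)^{1/2}\Phi\|,\\ \|(\sigma_N(t)-\sigma(t))\Phi\|&\le C\|t\|_\infty N^{-1/2}\|(\mathcal N+1)\Phi\|.\end{aligned} \tag{6}$$

For $\varphi\in\mathcal M$ let $t_\infty(y)=gR(\cdot,y)\varphi(y)$ and $\mathbf c=\mathbf a+\sigma(t_\infty)$. On $\mathcal F_\varphi$ we have $\mathbf c=\mathbf a+\mathbf b+gR\rho\,\mathbf a$. Define forms on $\mathcal F$ by
$$\mathcal K(\Phi)=g^2\big\langle\Phi,d\Gamma(\rho R\rho+\varphi^2\overline R\,\overline\varphi^2)\Phi\big\rangle+2g\operatorname{Re}\langle\mathbf b\Phi,\rho\,\mathbf a\Phi\rangle,$$
$$\mathfrak B(\Phi)=\langle\Phi,d\Gamma(g\rho-\mu)\Phi\rangle-\mathcal K(\Phi).$$
Then $|\mathfrak B|\le C_0\langle\mathcal N+1\rangle$, uniformly for $\varphi\in\mathcal M$. Expanding the square gives, on $\mathcal F_\varphi$,
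$$\mathbb H_\varphi(\Phi)=\|\mathbf c\Phi\|_h^2+g\|\sqrt\rho\,\mathbf a\Phi\|^2+\mathfrak B(\Phi). \tag{7}$$

## 3. Expansion about a condensate

Let normalized functions $\varphi_N$ converge in $D(h)$ to $\varphi\in\mathcal M$. In this section $p,q,U,\alpha,\xi,\nu$ and the centering $\tilde t$ refer to $\varphi_N$, while $\mathbf c,\mathcal K,\mathfrak B$ refer to $\varphi$. For normalized $\Psi=\Psi_N$ put
$$r_N=q(h+2g\rho_N)\varphi_N,\qquad\mathfrak m=1+N\|q_2\Psi\|_h^2\ \ge\ \langle\mathcal N+1\rangle .$$
We assume
$$\|\Psi\|_h\le C,\qquad\|q_1\Psi\|\to0,\qquad\langle\mathcal N^2\rangle=o(N\mathfrak m). \tag{8}$$
The last condition gives $\|q_1q_2\Psi\|^2=o(\mathfrak m/N)$.

Let $T$ be a fixed finite-rank spectral projection of $h$, possibly zero, with orthonormal eigenfunctions $u_1,\dots,u_d$. Put $u_0=\varphi_N$ and $\alpha_0=\alpha$. For $m\ge1$ put $\alpha_m=\int\overline{u_m}\,\xi\,dx$. Define
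$$\theta=\sum_mu_m\alpha_m=\varphi_N\alpha+T\xi,\qquad Z=\sum_m\nu(t_{u_m})\alpha_m,$$
$$S=\frac N2\sum_{j\ge2}\int v(x-x_j)\,|\Psi-f(x-x_j)\theta|^2\ \ge0 .$$

**Proposition 3.** *Under (8),*
$$\begin{aligned}\langle H\rangle={}&N\mathcal E(\varphi_N)+2N\operatorname{Re}\langle r_N\alpha,\xi\rangle+\|\sqrt N\xi+Z\|_h^2+S\\&+g\|\sqrt\rho\,\mathbf a\Phi\|^2-g\|\sqrt\rho\,(1-T)\mathbf a\Phi\|^2+\mathfrak B(\Phi)+c(\varphi)+o(\mathfrak m),\end{aligned} \tag{9}$$
*and*
$$\|U(\sqrt N\xi+Z)-\mathbf c\Phi\|^2=o(\mathfrak m). \tag{10}$$

*Proof.* By symmetry, $\langle H\rangle=N\|\Psi\|_h^2+\frac N2\sum_{j\ge2}\langle v(x-x_j)\rangle$. Pointwise,
$$\tfrac N2v|\Psi|^2=\tfrac N2v|\Psi-f\theta|^2+2G\operatorname{Re}(\overline\theta\Psi)-(G-Gk/N)|\theta|^2 .$$
Let $\mathcal G=\sum_{j\ge2}G_{x_j}$, so that $\sqrt N\,hZ=(\mathcal G-nG*\rho_N)\theta$. Completing the square in $\xi$ gives the exact identity
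$$\langle H\rangle=\|\sqrt N\xi+Z\|_h^2+S+I_1+I_2-I_3,$$
where
$$\begin{aligned}I_1&=N\|\varphi_N\alpha\|_h^2+2\operatorname{Re}\big\langle(Nh+nG*\rho_N)\varphi_N\alpha,\xi\big\rangle+n\big\langle\alpha,(G*\rho_N)(x_2)\alpha\big\rangle,\\ I_2&=2n\operatorname{Re}\langle T\xi,(G*\rho_N)\xi\rangle-\langle T\xi,\mathcal G\,T\xi\rangle,\\ I_3&=\|Z\|_h^2-N^{-1}\sum_{j\ge2}\langle\theta,(Gk)_{x_j}\theta\rangle .\end{aligned}$$

*The terms $I_1$ and $I_2$.* For bounded $F$ we have $p\tilde Fp=0$. Consider a matrix element of $F(x_2)$ between two copies of $\xi$, or between $\alpha_m$ and $\alpha_{m'}$ with $m,m'\ge1$. In it, $F(x_2)$ can be replaced by $\int\rho_NF$ at a cost
$$C\|F\|_\infty\|\xi\|\,\|q_2\xi\|=o(\mathfrak m/N). \tag{11}$$
By symmetry and (11),
$$\begin{aligned}\langle\alpha,\rho_N(x_2)\alpha\rangle&=\langle\Psi,\rho_N(x)\Psi\rangle-\langle\xi,\rho_N(x_2)\xi\rangle\\&=(1-2\|\xi\|^2)\int\rho_N^2+2\operatorname{Re}\langle\rho_N\varphi_N\alpha,\xi\rangle+\|\sqrt{\rho_N}\,\xi\|^2+o(\mathfrak m/N).\end{aligned}$$
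By (4) and Sobolev's inequality, replacing $G*\rho_N$ by $g\rho_N$ costs $o(1)$. Thus
$$I_1=N\mathcal E(\varphi_N)+2N\operatorname{Re}\langle r_N\alpha,\xi\rangle-g\int\rho^2+\langle\Phi,d\Gamma(g\rho-\mu)\Phi\rangle+o(\mathfrak m).$$
Using (11) with $F=G*(\overline{u_m}u_{m'})$, we may replace $\mathcal G$ by $nG*\rho_N$ in $I_2$. Hence
$$I_2=g\|\sqrt\rho\,\mathbf a\Phi\|^2-g\|\sqrt\rho\,(1-T)\mathbf a\Phi\|^2+o(\mathfrak m).$$

*The diagonal part of $I_3$.* Put $K_{mm'}(y,y')=\langle\tilde t_{u_m}(y),\tilde t_{u_{m'}}(y')\rangle_h$. Then
$$I_3=\frac nN\sum_{m,m'}\langle\alpha_m,D_{mm'}(x_2)\alpha_{m'}\rangle+\frac{n(n-1)}N\sum_{m,m'}\langle\alpha_m,K_{mm'}(x_2,x_3)\alpha_{m'}\rangle, \tag{12}$$
with $D_{mm'}(y)=K_{mm'}(y,y)-\big((Gk)*(\overline{u_m}u_{m'})\big)(y)$.

By (5), $D_{mm'}$ differs by a bounded function from the polarization of $\mathfrak s$. Lemma 2 gives $|D_{mm'}|\le\varepsilon h+C_\varepsilon$. The vectors $q_2\alpha$ and $\alpha_m$, $m\ge1$, tend to zero and have bounded $h_2$-energy. So the first sum in (12) equals
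$$\int\rho_ND_{00}+o(1)=\int\rho_N\mathfrak s_{\varphi_N}-\Big\|\int\rho_Nt_{\varphi_N}\Big\|_h^2+o(1)=g^2\vartheta(\varphi)-g^2\langle\rho\varphi,R\rho\varphi\rangle+o(1).$$

*The off-diagonal part.* Insert $(p_2+q_2)(p_3+q_3)$ on both sides of $K=K_{mm'}$. Define the *order* of each resulting vector as its number of factors $q_2,q_3$, plus one if its index $m$ is nonzero.

By (5) and Hardy's inequality, $|K|^2\le Ch_2$ and $|K|^2\le Ch_3$. Thus a vector $\psi$ of order at least one satisfies $\|K\psi\|^2\le C\mathfrak m/N$. A vector of order at least two has squared norm $o(\mathfrak m/N)$. Pairings of these two types therefore contribute $o(\mathfrak m)$ to (12).

Since $p_2Kp_2=p_3Kp_3=0$, only two kinds of terms remain:

* those with $m=m'=0$ and exactly one $q$ in each of the variables $x_2,x_3$;
* pairings of order zero with order three.

Multiplied by $\varphi_N$ or $\overline{\varphi_N}$ in each variable, the kernels $K$ are bounded in Hilbert–Schmidt norm. For $m\ge1$ we have $U\alpha_m=N^{-1/2}a(u_m)\Phi$. So the terms of the second kind contribute at most
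$$CN^{-1/2}\|(\mathcal N+1)^{1/2}\Phi\|\,\|(\mathcal N+1)\Phi\|=o(\mathfrak m).$$

In the terms of the first kind, apply $U$ and replace the square-root factors by one. This costs $CN^{-1}\langle(\mathcal N+1)^2\rangle=o(\mathfrak m)$. What is left is the normal-ordered expression
$$\iint\langle t_{\varphi_N}(y),t_{\varphi_N}(y')\rangle_h\,\big\langle\Phi,\,{:}(\varphi_Na^*+\overline{\varphi_N}a)_y(\varphi_Na^*+\overline{\varphi_N}a)_{y'}{:}\,\Phi\big\rangle\,dy\,dy' .$$
The centering has dropped out because $a(\varphi_N)\Phi=0$. The operators $R\varphi_N$ converge in Hilbert–Schmidt norm, and convolution with $G$ converges strongly to $g$. So the kernel converges in $L^2$ to $g^2\overline{\varphi(y)}R(y,y')\varphi(y')$, and the expression equals $\mathcal K(\Phi)+o(\mathfrak m)$. This proves (9).

For (10), the terms of $Z$ with $m\ge1$ have norm at most $CN^{-1/2}\|\mathcal N\Phi\|$. For the term $m=0$, use (6), the bound $\sup_y\|t_{\varphi_N}(y)\|\le C$, and the same Hilbert–Schmidt convergence. ∎

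## 4. A measurement that commutes with the interaction

Let $\mathcal V=\sum_{i<j}v(x_i-x_j)$.

**Lemma 4.** *Let $b=|u\rangle\langle u|$, with $\|u\|=1$ and $\|hu\|\le C$. There is a bounded self-adjoint operator $B$ on $L^2(\mathbb R^{3N})$ that preserves the form domain and commutes with permutations and with $\mathcal V$. For every $j$ it satisfies*
$$\|B-d\Gamma(b)\|+\|[\mathcal D_j,B]\|+\|[B,[\mathcal D_j,B]]\|\le C .$$

*Proof.* Let $0\le\chi_0\le1$ be smooth, zero on $[0,r_0]$ and one on $[2r_0,\infty)$. Put
$$C_i=\chi_0\big(N\min_{l\ne i}|x_i-x_l|\big),\qquad B=\sum_iC_ib_iC_i .$$
The $i$th summand annihilates $v(x_i-x_l)$ on both sides and commutes with all other pair potentials. So $[B,\mathcal V]=0$.

Let $1_{il}$ be the indicator of $|x_i-x_l|\le2r_0/N$. Since $u$ is bounded,
$$\|1_{il}b_i\|\le CN^{-3/2},\qquad\big\|(\max_{l\neq i}1_{il})\,b_i\big\|\le C/N. \tag{13}$$
Thus $\|(1-C_i)b_i\|\le C/N$, which gives $\|B-d\Gamma(b)\|\le C$.

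We use the following consequence of the pointwise Cauchy–Schwarz inequality.

> $(*)$ Suppose at most $N$ functions $m_i$ are given, and only boundedly many are nonzero at each point. If operators $T_i$ satisfy $\|m_iT_i\|\le CN^{-1/2}$, then $\|\sum_im_iT_i\|\le C$.

Fix $j$ and put $m_i=\nabla_jC_i$. Componentwise,
$$[\mathcal D_j,B]=X+X^*+C_j[\mathcal D,b]_jC_j,\qquad X=\sum_im_ib_iC_i,$$
and $[\mathcal D,b]$ is bounded. For $i\ne j$ we have $|m_i|\le CN1_{ij}$, and $m_i$ vanishes unless $x_j$ is the nearest neighbor of $x_i$.

In almost every configuration, $x_j$ is the nearest neighbor of only boundedly many points, because two such points subtend an angle of at least $\pi/3$ at $x_j$. Also $\|m_jb_j\|\le C$ by (13). So $(*)$ gives $\|X\|\le C$. This bounds the first commutator and shows that $B$ preserves the form domain.

For the double commutator we may replace the outer $B$ by $d\Gamma(b)$. Write $\partial=[d\Gamma(b),\cdot\,]$. This is a derivation, with $\partial b_i=0$ and $\|\partial[\mathcal D,b]_j\|\le C$. Let a superscript $(l)$ mean that particle $l$ is omitted from the minimum defining $C_i$. Functions carrying this superscript commute with $b_l$.

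First, $|C_i-C_i^{(l)}|\le1_{il}$, so (13) gives $\|\partial C_i\|\le CN^{-1/2}$. Since $\sum_i\|m_ib_i\|\le C\sqrt N$, the terms in which $\partial$ falls on some $C_i$ have bounded sum.

Next, for $l\ne j$, the function $m_j-m_j^{(l)}$ is bounded by $CN1_{jl}$. It vanishes unless $x_l$ is the nearest neighbor of $x_j$. So $(*)$ and its adjoint give $\|\partial m_j\|\le C$.

It remains to bound $\sum_{i\ne j}\sum_l[b_l,m_i]b_iC_i$.

* The terms with $l=j$ have bounded sum by $(*)$.
* The terms with $l=i$ have bounded sum by $(*)$ and the estimate $\|b_im_ib_i\|\le CN^{-2}$.
* For $l\ne i,j$, replace $m_i$ by $m_i-m_i^{(l)}$, which is bounded by $CN1_{ij}1_{il}$. By (13), each of these fewer than $N^2$ terms has norm at most $CN^{-2}$. ∎

**Measuring $B$ with resolution $L\ge1$.** Fix a real even $m\in C_c^\infty(-1,1)$ with $\int m^2=1$, and put $M_z=L^{-1/2}m((B-z)/L)$. The measurement produces the state $M_z\Psi/\|M_z\Psi\|$ with probability $\|M_z\Psi\|^2dz$. In this state, the spectral support of $B$ lies in $[z-L,z+L]$.

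By Plancherel's theorem, the average of any expectation after the measurement is
$$\int\langle M_z\Psi,YM_z\Psi\rangle\,dz=\int\langle e^{itB}\Psi,Ye^{itB}\Psi\rangle\,d\lambda_L(t). \tag{14}$$
Here $\lambda_L$ is an even probability measure with second moment $C/L^2$. Lemma 4 gives
$$\|e^{-itB}\mathcal D_je^{itB}-\mathcal D_j\|\le C|t|,\qquad\big\|e^{-itB}\mathcal D_je^{itB}-\mathcal D_j-it[\mathcal D_j,B]\big\|\le Ct^2 .$$
The term linear in $t$ averages to zero, and $\mathcal V$ is unchanged. Therefore
$$\text{the average energy increases by at most }C(N+\langle H\rangle)/L^2. \tag{15}$$

When $b=p$, put $\mathcal N'=N-B+\|B-d\Gamma(p)\|$. Then $\mathcal N\le\mathcal N'\le\mathcal N+C$.

**Lemma 5.** *For normalized $\varphi_N$ bounded in $D(h)$, every state satisfies $\mathfrak m\le C(1+\langle\mathcal N\rangle+\langle H\rangle-E_N)$.*

*Proof.* Put $\Delta=\langle H\rangle-E_N$ and
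$$Y=\sum_j\langle\mathcal D_j\Psi,\mathcal N'\mathcal D_j\Psi\rangle+\langle\mathcal N'\mathcal V\rangle\ \ge\ N(N-1)\|q_2\Psi\|_h^2 .$$
By Lemma 4 and $0\le E_N\le CN$,
$$\langle\mathcal N'\Psi,H\Psi\rangle=Y+O(N+\Delta),\qquad\langle\mathcal N'\Psi,H\mathcal N'\Psi\rangle\le CN(Y+1).$$
The Cauchy–Schwarz inequality for the nonnegative form $H-E_N$ gives
$$Y\le E_N\langle\mathcal N'\rangle+C(N+\Delta)+C\sqrt{N(Y+1)\Delta}.$$
Hence $Y\le CN(1+\langle\mathcal N\rangle+\Delta)$. ∎

## 5. The lower bound

**Proposition 6.** *Let $\Psi_N$ satisfy $\langle H\rangle\le E_N+C$. Let $O_N\ge0$ satisfy $\langle O_N\rangle\le C$ and*
$$\|O_N\|+\|[O_N,d\Gamma(b)]\|=o(\sqrt N)\quad\text{for each rank-one projection }b.$$
*For every $\varepsilon>0$ there are a subsequence, a $\varphi\in\mathcal M$, and states $\Psi_N'$ condensing on $\varphi$, such that*
$$\langle H+O_N\rangle_{\Psi_N'}\le\langle H+O_N\rangle_{\Psi_N}+\varepsilon+o(1), \tag{16}$$
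*and $\langle H\rangle_{\Psi'_N}-Ne$ has a limit in $(-\infty,\infty]$ that is at least $e_2(\varphi)$.*

*Proof.* Let $P=1(h\le\Lambda)$ and $d=\operatorname{rank}P$. Choose $\Lambda>\max(2e,16(C_0+1))$ so large that $\|P^\perp t_\infty\|_{L^2(\rho)}\le1/8$ for all $\varphi\in\mathcal M$. This is possible because $\mathcal M$ is compact.

**Step 1: fixing the low modes.** Choose rank-one projections $b^1,\dots,b^{d^2}$ that span the operators on $\operatorname{Ran}P$. Measure the corresponding operators $B^i$ in turn, with resolution $L=K\sqrt N$, where $K\ge1$ is fixed. By (14) and (15), the average of $H+O_N$ increases by at most $C/K^2+o(1)$.

Just after the $i$th measurement, $\|(B^i-z_i)\Psi\|\le L$. We have $\|[B^i,B^j]\|\le CN$. So, by (14), each later measurement increases the root mean square of this norm by at most $CN/L$. Hence $\mathsf V=\sum_i\operatorname{Var}(d\Gamma(b^i))$ has final average at most $CK^2N$.

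Select an outcome $\Psi_N'$ for which $\langle H-E_N+O_N\rangle+\mathsf V/(K^3N)$ does not exceed its average. For large $K$ this gives (16), together with $\langle H\rangle\le E_N+C$ and $\mathsf V\le CN$. From now on constants may depend on $\varepsilon$.

Let $a_1,\dots,a_d$ be the annihilation operators of an orthonormal basis of $\operatorname{Ran}P$. Put $\gamma_{ij}=\langle a_j^*a_i\rangle$ and $n_P=d\Gamma(P)$. Then
$$CN\ge\sum_{i,j}\|(a_j^*a_i-\gamma_{ij})\Psi_N'\|^2=\langle n_P(n_P+d-1)\rangle-\operatorname{Tr}\gamma^2\ge\operatorname{Tr}\gamma\,(\operatorname{Tr}\gamma-\|\gamma\|).$$
Moreover, $\operatorname{Tr}\gamma\ge N-\langle H\rangle/\Lambda\ge N/3$. Let $u_N$ be a normalized top eigenvector of $\gamma$, and put $\Pi_N=P-|u_N\rangle\langle u_N|$. We have shown that
$$\langle d\Gamma(\Pi_N)\rangle\le C. \tag{17}$$

**Step 2: the reference function.** Pass to a subsequence along which $\Pi_N\to\Pi$. By Theorem A, we may assume that $\Psi_N'$ has a limit measure. By (17), this measure is supported in $\mathcal M\cap\ker\Pi$.

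Let $\varphi,\varphi'$ lie in this set. Since $\|P^\perp\varphi\|^2\le e/\Lambda<1/2$, we can write $\varphi'=\lambda\varphi+\zeta$ with $P\zeta=0$. The GP equation for $\varphi$ gives
$$0=\mathcal E(\varphi')-e=\langle\zeta,(h+2g\rho-\mu)\zeta\rangle+g\int(|\varphi'|^2-\rho)^2\ge(\Lambda-2e)\|\zeta\|^2 .$$
Thus $\zeta=0$, and $\Psi_N'$ condenses on a single $\varphi$.

Let $\varphi_N$ minimize $\mathcal E$ on the unit sphere of $\ker\Pi_N$. Testing with the normalization of $(1-\Pi_N)\varphi$ shows that $\delta_N:=\mathcal E(\varphi_N)-e\to0$. By compactness and the uniqueness just proved, $\varphi_N\to\varphi$ in $L^2\cap L^4$ after adjusting phases. The Euler–Lagrange equation is
$$(h+2g\rho_N)\varphi_N=\mu_N\varphi_N+r_N,\qquad r_N=\Pi_N(h+2g\rho_N)\varphi_N\to\mu\Pi\varphi=0,$$
with $\mu_N\to\mu$. So $\varphi_N\to\varphi$ in $D(h)$.

The left side of (2) is at least $e$. Use (2) at $\varphi_N$, with $\eta$ a small fixed multiple of $-r_N\in\operatorname{Ran}P$. This gives
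$$\|r_N\|^2\le C\delta_N. \tag{18}$$

Pass to a subsequence along which $\langle H\rangle_{\Psi_N'}-Ne$ has a limit in $[-\infty,\infty]$. We may assume this limit is not $+\infty$. From now on, excitations are defined relative to $\varphi_N$.

**Step 3: removing large excitation numbers.** Fix $\varepsilon'>0$. Measure the operator $B$ associated with $p$, with resolution $N^{3/4}$. The average energy increases by $o(1)$.

Both $Y=d\Gamma(\Pi_N)$ and $Y=\mathcal N$ commute with $d\Gamma(p)$. So Lemma 4 gives
$$\|Y^{1/2}e^{itB}\Psi_N'\|\le\|Y^{1/2}\Psi_N'\|+C\sqrt N|t| .$$
The averages of these two operators therefore remain $O(1)$ and $o(N)$, respectively. Consider
$$\langle H-E_N\rangle+\beta\langle d\Gamma(\Pi_N)\rangle+\beta_N\langle\mathcal N\rangle/N,$$
where $\beta>0$ is small and $\beta_N\to\infty$ slowly. Select an outcome $\Psi$ for which this quantity does not exceed its average. Then $\Psi$ satisfies (17) and $\langle\mathcal N\rangle=o(N)$, and its energy is at most $\langle H\rangle_{\Psi_N'}+\varepsilon'+o(1)$.

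In $\Psi$, the spectral support of $\mathcal N'$ has diameter at most $2N^{3/4}$. It therefore lies in $[0,o(N)]$. Thus $\langle\mathcal N^2\rangle=o(N)\langle\mathcal N+1\rangle$, and (8) holds. Lemma 5 gives $\mathfrak m\le C\langle\mathcal N+1\rangle$.

**Step 4: a priori bounds.** Apply Proposition 3 with $T=0$, and put $X=\|\sqrt N\xi+Z\|_h$. By (10), for each fixed $\Lambda'$,
$$\|1(h>\Lambda')\mathbf a\Phi\|\le\frac X{\sqrt{\Lambda'}}+\big(2\|1(h>\Lambda')t_\infty\|_{L^2(\rho)}+o(1)\big)\langle\mathcal N+1\rangle^{1/2}. \tag{19}$$
We have $a(\varphi_N)\Phi=0$, $P\varphi_N\in\mathbb Cu_N$ and $\|P^\perp\varphi_N\|\le\|P\varphi_N\|$. It follows that $\|a(u_N)\Phi\|\le\|P^\perp\mathbf a\Phi\|$. So (17) gives $\langle\mathcal N\rangle\le C+2\|P^\perp\mathbf a\Phi\|^2$. Inserting (19) with $\Lambda'=\Lambda$ yields
$$\langle\mathcal N\rangle\le C+8X^2/\Lambda .$$
By (17) and (18), the linear term in (9) has modulus at most $C\sqrt{N\delta_N}$. Hence
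$$\langle H\rangle-Ne\ge N\delta_N-C\sqrt{N\delta_N}+X^2-(C_0+1)\langle\mathcal N\rangle-C\ge\tfrac12(N\delta_N+X^2)-C .$$
So the left side is bounded below, and $N\delta_N$, $X$ and $\mathfrak m$ are bounded. By (19),
$$\lim_{\Lambda'\to\infty}\limsup_{N\to\infty}\|1(h>\Lambda')\mathbf a\Phi\|=0. \tag{20}$$

**Step 5: the limit.** Pass to a subsequence along which $N\delta_N\to\delta$ and $\sqrt Nr_N\to r$. We may also assume that the mean $\langle\Phi,a_x\Phi\rangle$ converges weakly in $L^2$ to some $\eta\perp\varphi$, and that the two-point functions $\langle a^*a\rangle$ and $\langle aa\rangle$ of $\Phi$ converge weakly. By (20), $\langle a^*a\rangle$ converges in trace norm.

Subtract the contribution of the mean from the limiting two-point functions. The result is a nonnegative generalized one-particle density matrix on $\varphi^\perp$ with finite particle number. Every such matrix is that of a centered quasi-free state [N, Theorem 1.6(i)]. Call this state $\omega$.

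Apply (9) with $T=1(h\le\Lambda')$. Drop $S$, and note that (10) gives $\|\sqrt N\xi+Z\|_h\ge\|T\mathbf c\Phi\|_h-o(1)$. The linear term tends to $2\operatorname{Re}\langle r,\eta\rangle$. Each remaining quadratic expectation converges to its value in $\omega$ plus its classical value, obtained by substituting $\eta(x)$ for $a_x$.

The classical value of $\mathbb H_\varphi$ is
$$\|\eta+gR\varphi^2\overline\eta\|_h^2+\langle\eta,(4g\rho-\mu-g^2\varphi^2\overline R\,\overline\varphi^2)\eta\rangle={\rm Hess}_\varphi(\eta).$$
Let $\Lambda'\to\infty$, and use monotone convergence, (20) and (7). We obtain $\eta\in\mathcal Q$ and
$$\liminf(\langle H\rangle-Ne)\ge\big[\delta+2\operatorname{Re}\langle r,\eta\rangle+{\rm Hess}_\varphi(\eta)\big]+\omega(\mathbb H_\varphi)+c(\varphi).$$
The bracket is nonnegative. To see this, apply (2) at $\varphi_N$ to $q\eta/\sqrt N$, subtract $e$, multiply by $N$, and take the limit. The remaining terms sum to at least $e_2(\varphi)$. Since $\varepsilon'$ was arbitrary, the proposition follows. ∎

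Apply Proposition 6 to ground states, with $O_N=0$, along arbitrary subsequences. This gives
$$E_N\ge Ne-C,\qquad\liminf(E_N-Ne)\ge\inf_{\mathcal M}e_2. \tag{21}$$

## 6. The upper bound

Fix $\varphi\in\mathcal M$. In Section 3 take $\varphi_N=\varphi$, so that $r_N=0$. The cutoff radius $\ell$ is now chosen small, depending only on $\|\varphi\|_\infty$ and $g$. Note that $\|k\|_1+\|k\|_2\to0$ as $\ell\to0$, uniformly in $N$.

### 6.1 Jastrow states

Put $s=k*\rho-\frac12\int\rho\,(k*\rho)$, and define
$$\hat k(x,y)=k(x-y)-s(x)-s(y),\qquad1+\tau(x,y)=\big(1-k(x-y)/N\big)e^{(s(x)+s(y))/N}.$$
Then $\int\hat k(x,y)\rho(y)\,dy=0$, and $s$ and $\nabla s$ are bounded. Moreover,
$$\begin{gathered}0\le1+\tau\le e^{-\hat k/N}\le e^{C/N},\\ |\tau+\hat k/N|\le C(1+k)/N^2,\qquad|\nabla_x(\tau+\hat k/N)|\le C(1+k+|\nabla k|)/N^2.\end{gathered} \tag{22}$$

Fix $\eta\in D(h)$ with $\eta\perp\varphi$. Put
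$$\varphi_\eta=\varphi+\eta/\sqrt N,\qquad\varrho=|\varphi_\eta|^2/\|\varphi_\eta\|^2,\qquad\varpi=\rho+|\eta|^2 .$$
Then $\|\varrho-\rho\|_{L^1\cap L^\infty}\le CN^{-1/2}$. For $0\le m\le3$ define the following functions of $x_{m+1},\dots,x_N$:
$$F^{[m]}=\prod_{m<i<j}(1+\tau(x_i,x_j)),\qquad\Psi^{[m]}=F^{[m]}\prod_{j>m}\varphi_\eta(x_j),$$
$$J^{[m]}(x)=\prod_{j>m}(1+\tau(x,x_j)),\qquad\mathcal A^{[m]}=\sqrt N(\varphi_\eta J^{[m]}-\varphi).$$
We have $0\le J^{[m]}\le C$. The trial vector is
$$\Psi=\Psi^{[0]}=\varphi_\eta(x)J^{[1]}(x)\Psi^{[1]} .$$
Let $\mathbb P$ be the product of the probability measures $\varrho(x_j)dx_j$. Let $\mathbb E_m$ denote integration against $|\Psi^{[m]}|^2$.

**Lemma 7.** *For small $\ell$ and large $N$, one has $\|F^{[m]}\|_{L^{20}(\mathbb P)}\le C$ and $\|\Psi\|\ge1/C$.*

*Proof.* This is an exponential moment bound of the type in [JW]. We use the standard decoupling argument.

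We have $F^{[m]}\le e^{-Y}$, where $Y=N^{-1}\sum_{i<j}\hat k(x_i,x_j)$. Write
$$\hat k(x,y)=\check k(x,y)+l(x)+l(y)+l_0,$$
with $\check k$ centered for $\varrho$ in each variable and $\int l\varrho=0$. Then $\|l\|_\infty\le CN^{-1/2}$ and $|l_0|\le C/N$. By Hoeffding's lemma, the contribution of $l$ and $l_0$ to $Y$ has bounded exponential moments of every order. It remains to bound $\int e^{-40\check Y}d\mathbb P$, where $\check Y=N^{-1}\sum_{i<j}\check k(x_i,x_j)$.

Let $I$ be a uniformly random set of indices. Then $\check Y$ is the average over $I$ of $2N^{-1}\sum_{i\in I,j\notin I}\check k(x_i,x_j)$. By Jensen's inequality we may fix $I$.

The function $y=-80N^{-1}\sum_{j\notin I}\check k(\cdot,x_j)$ is centered. For small $\ell$ it satisfies $y\le160\|k*\varrho\|_\infty\le1$. Since $e^y\le1+y+y^2$ for $y\le1$, integrating over the variables in $I$ leaves at most
$$\exp\Big(\frac{6400}N\Big\|\sum_{j\notin I}\check k(\cdot,x_j)\Big\|_{L^2(\varrho)}^2\Big).$$
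The summands are independent and centered, with norm at most $\beta=2\|\varrho\|_\infty^{1/2}\|k\|_2$. By the bounded differences inequality, the norm of their sum exceeds $\beta\sqrt N(1+t)$ with probability at most $e^{-t^2/2}$. So the expectation is bounded once $6400\beta^2\le1/4$.

For the lower bound, note three facts:

* $Y$ is bounded in $L^2(\mathbb P)$.
* $Y'=N^{-2}\sum_{i<j}k(x_i-x_j)^2$ is bounded in $L^1(\mathbb P)$.
* With probability $1-O(1/N)$, every $k(x_i-x_j)$ is at most $N/2$. In that case $F^{[0]}\ge e^{-Y-Y'}$.

So $F^{[0]}\ge1/C$ with probability at least $1/2$. ∎

By Lemma 7 and Hölder's inequality, every random variable $Y$ satisfies
$$(\mathbb E_m|Y|^{9/4})^{4/9}\le C\|Y\|_{L^{5/2}(\mathbb P)}. \tag{23}$$
We also use the Marcinkiewicz–Zygmund inequality. For $r\ge2$, a sum of at most $N$ independent copies of a centered Hilbert-space-valued variable $Y$ has $L^r$ norm at most $C_r\sqrt N\|Y\|_{L^r}$.

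Write $\tau_j=\tau(x,x_j)$, and put
$$\Theta(x)=N^{-1/2}\sum_{j\ge2}\hat k(x,x_j),\qquad\varsigma=\Big|\sum_j\tau_j\Big|+\Big(\sum_j\tau_j^2\Big)^{1/2}.$$
Uniformly in $x$, we have $\|\tau_j\|_{L^{8/3}(\mathbb P)}\le C/N$ and $|\int\tau_j\,d\mathbb P|\le CN^{-3/2}$. Hence $\|\varsigma\|_{L^{8/3}(\mathbb P)}\le CN^{-1/2}$. A telescoping comparison of $J^{[m]}$ with $e^{\sum\tau_j}$, together with $J^{[m]}\le C$, gives
$$\Big|J^{[m]}-1-\sum_j\tau_j\Big|\le C\min(\varsigma,\varsigma^2)\le C\varsigma^{16/15}. \tag{24}$$
By (22)–(24), uniformly in $x$,
$$\begin{gathered}(\mathbb E_m|\mathcal A^{[m]}(x)|^{9/4})^{8/9}\le C\varpi(x),\qquad\mathbb E_m|J^{[m]}(x)-1|^9\to0,\\ \mathbb E_1\big|\sqrt N(J^{[1]}(x)-1)+\Theta(x)\big|^2\to0.\end{gathered} \tag{25}$$

Finally, $\alpha=\kappa\Psi^{[1]}$, where $\kappa=1+\int\overline\varphi\varphi_\eta(J^{[1]}-1)\,dx$. By (22), (24) and the centering of $\hat k$,
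$$N|\kappa-1|\le C+CN\int\varpi\varsigma^2dx\le C+C\|\Theta\|_{L^2(\varpi)}^2 .$$
The right side has bounded moments of every order under $\mathbb P$. By (5), $N^{-1}\|\nu(t_\varphi)\|_h^2$ is bounded in $L^2(\mathbb P)$. Hölder's inequality therefore gives
$$\mathbb E_1\big[|\kappa-1|^2\big(N+\|\nu(t_\varphi)\|_h^2\big)\big]\le C/N. \tag{26}$$

### 6.2 The limit vector

Put $z(y)=q(k_y\varphi)$, so that $\nu(z)=\varphi\Theta$. Let $z_\infty$ be its uniform limit in $L^2$. For small $\ell$, we have $\|z\|_\infty\le1/100$.

Take $T=0$. By (26),
$$\sqrt N\xi+Z=\Xi_{\rm reg}+\Xi_{\rm sing}+o(1)\quad\text{in the norm }\|\cdot\|_h, \tag{27}$$
where
$$\Xi_{\rm reg}=\big(\eta+\nu(t_\varphi-z)\big)\Psi^{[1]},$$
$$\Xi_{\rm sing}=\big[\varphi\big(\sqrt N(J^{[1]}-1)+\Theta\big)+\eta(J^{[1]}-1)\big]\Psi^{[1]}.$$
By (25), $\Xi_{\rm sing}\to0$ in $L^2$. In view of (26), this says that $\Phi_N=U\Psi$ satisfies
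$$\mathbf a\Phi_N+\sigma_N(z)\Phi_N-\eta\otimes(1-\mathcal N/N)^{1/2}\Phi_N\to0. \tag{28}$$
With (6), this shows that $\langle\mathcal N\rangle$ is bounded. Now apply $1(\mathcal N\ge j)$ to (28). We find that the number
$$\beta=\lim_{j\to\infty}\limsup_{N\to\infty}\|1(\mathcal N\ge j)\mathcal N^{1/2}\Phi_N\|$$
satisfies $\beta\le\frac4{100}\beta$. Thus $\beta=0$, and $\langle\mathcal N^2\rangle=o(N)$. Using (6) again,
$$(\mathbf C-\eta)\Phi_N\to0,\qquad\mathbf C:=\mathbf a+\sigma(z_\infty). \tag{29}$$

The component of $\mathbf C$ along $u\perp\varphi$ is $C(u)=a(u+K_1u)+a^*(K_2u)$, where
$$K_1u=q[\varphi\,k_\infty*(\overline\varphi u)],\qquad K_2u=q[\varphi\,k_\infty*(\varphi\overline u)].$$
Both maps have small Hilbert–Schmidt norm, and $K_1$ is self-adjoint. For scalar functions $t$, the operators $\sigma(t)$ commute with one another. Hence
$$[C(u),C(u')]=0,\qquad[C(u),C(u')^*]=\langle u,Mu'\rangle,\qquad M=1+2K_1 .$$
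So $a(u)\mapsto C(M^{-1/2}u)$ preserves the commutation relations. It is invertible, being close to the identity, and its creation part is Hilbert–Schmidt. By Shale's theorem [N, Theorem 1.2], it is implemented by a unitary $\mathbb U$:
$$\mathbf C=(M^{1/2}\otimes\mathbb U)\,\mathbf a\,\mathbb U^*. \tag{30}$$
The operators $\mathbb U$, $\mathbb U^*$ and the Weyl operators are bounded on $D(\mathcal N^{1/2})$.

Let $\Omega_\eta$ be the image under $\mathbb U$ of the normalized coherent vector with parameter $M^{-1/2}\eta$. By (29) and (30), the component of $\Phi_N$ orthogonal to $\Omega_\eta$ tends to zero in $D(\mathcal N^{1/2})$. By Lemma 7, we can multiply all the $\Psi^{[m]}$ by a common bounded sequence of scalars so that
$$\Phi_N\to\Omega_\eta\quad\text{in }D(\mathcal N^{1/2}). \tag{31}$$

### 6.3 The energy of a Jastrow state

**Lemma 8.** *For these vectors, $\|\Psi\|_h$ and $\mathfrak m$ are bounded, and*
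$$\langle\Psi,(H-Ne)\Psi\rangle\to\mathbb H_\varphi(\Omega_\eta)+c(\varphi)<\infty .$$

*Proof. The regular part.* We have $t_\varphi(y)-z(y)=d_\varphi(y)+(k*\rho)(y)\varphi$. By Lemma 2, this converges in $L^2\cap L^{5/2}(\mathbb R^3;\mathcal Q)$, to $t_\infty-z_\infty$.

For $t$ in this space, (23), the Marcinkiewicz–Zygmund inequality and the bound on $\varrho-\rho$ give
$$\|\nu(t)\Psi^{[1]}\|_h\le C\|t\|_{L^2\cap L^{5/2}} .$$
We may therefore approximate $t_\varphi-z$ by a fixed bounded $\mathcal Q$-valued function, and then apply (6), (26) and (31). This yields
$$U\Xi_{\rm reg}\to\big(\eta+\sigma(t_\infty-z_\infty)\big)\Omega_\eta=\mathbf c\,\Omega_\eta\quad\text{in }\mathcal Q\otimes\mathcal F. \tag{32}$$

*The singular part.* We claim that
$$\|\Xi_{\rm sing}\|_h^2+S=g\|\sqrt\rho\,\mathbf a\Phi_N\|^2+o(1). \tag{33}$$
We shall use the bound $|\Psi^{[1]}|^2\le C\varrho(x_2)\varrho(x_3)|\Psi^{[3]}|^2$. We also use the following consequences of (3):
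$$\|\nabla k\|_1\le C,\qquad\|\nabla k\|_2^2=\int k(G-W)\le CN,\qquad\sup_y\int|\nabla k|\,k_y\le CN^{1/4}. \tag{34}$$

By (25), the terms of $\mathcal D\Xi_{\rm sing}$ containing $\mathcal D\varphi$ or $\mathcal D\eta$ tend to zero. In $\nabla J^{[1]}$, replace each $\nabla\tau_j$ by $-N^{-1}\nabla_x\hat k(x,x_j)$. By (22) and (34), the resulting error has squared norm $O(1/N)$. Let $\mathcal A_j$ be $\mathcal A^{[1]}$ with the factor $1+\tau_j$ omitted from $J^{[1]}$. Then
$$\mathcal D\Xi_{\rm sing}=-\frac1N\sum_{j\ge2}\nabla_x\hat k(x,x_j)\,\mathcal A_j\Psi^{[1]}+o(1)\quad\text{in }L^2. \tag{35}$$

The off-diagonal part of the squared norm of this sum is at most
$$\Big|\int\nabla_x\hat k(x,x_2)\cdot\nabla_x\hat k(x,x_3)\,\overline{\mathcal A_2}\,\mathcal A_3\,|\Psi^{[1]}|^2\Big| .$$
We have $|\mathcal A_2-\mathcal A^{[3]}|\le CN^{-1/2}|\varphi_\eta|(1+k(x-x_3))$, and similarly for $\mathcal A_3$. By (34), both can be replaced by $\mathcal A^{[3]}$ with error $o(1)$. Next,
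$$|\Psi^{[1]}|^2=|\varphi_\eta(x_2)\varphi_\eta(x_3)|^2\big[(1+\tau(x_2,x_3))J^{[3]}(x_2)J^{[3]}(x_3)\big]^2|\Psi^{[3]}|^2 .$$
The bracket can be replaced by one with error $o(1)$. For the factors $J^{[3]}$, use (25) and Hölder's inequality with exponents $9/8$ and $9$. For $\tau(x_2,x_3)$, use (34). The integrations over $x_2$ and $x_3$ then produce the factor
$$\Big|\int\nabla_x\hat k(x,y)|\varphi_\eta(y)|^2dy\Big|^2\le C/N .$$
So the off-diagonal part tends to zero.

On the support of $v(x-x_2)$,
$$\Psi=f(x-x_2)\,e^{(s(x)+s(x_2))/N}\varphi_\eta(x)J^{[2]}(x)\Psi^{[1]} .$$
By this formula and (26), the sum of $S$ and the diagonal part from (35) is
$$\iint D_N(x-y)\,|\varphi_\eta(y)|^2\,\mathbb E_2\big[|\mathcal A^{[2]}(x)|^2J^{[2]}(y)^2\big]\,dx\,dy+o(1),$$
where $D_N=Gf+|\nabla k|^2/N$. The nonnegative function $D_N$ concentrates at the origin. Its mass is $\int G-N^{-1}\int kW$, which tends to $g$. Thus $D_N*|\varphi_\eta|^2\to g\rho$ in $L^1$.

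Replacing $J^{[2]}(y)$ by one as before, we obtain $g\int\rho\,\mathbb E_2|\mathcal A^{[2]}|^2+o(1)$. The same replacements show that this equals $g\int\rho\,\mathbb E_1|\mathcal A^{[1]}|^2+o(1)$. By (26), $\sqrt N\xi=\mathcal A^{[1]}\Psi^{[1]}+o(1)$ in $L^2$. This proves (33).

*Conclusion.* The sequence $U\Xi_{\rm sing}$ is bounded in $\mathcal Q\otimes\mathcal F$ and tends to zero in $L^2\otimes\mathcal F$. So it tends weakly to zero in $\mathcal Q\otimes\mathcal F$. By (27), (32) and (33),
$$\|\sqrt N\xi+Z\|_h^2+S\to\|\mathbf c\,\Omega_\eta\|_h^2+g\|\sqrt\rho\,\mathbf a\Omega_\eta\|^2 .$$
Since $\|Z\|_h^2\le CN$, the norm $\|\Psi\|_h$ is bounded, and (8) holds. Proposition 3 and (7) give the asserted energy up to $o(\mathfrak m)$. Lemma 5 and (21) then give $\mathfrak m\le C+o(\mathfrak m)$. So $\mathfrak m$ is bounded. ∎

### 6.4 Linear combinations

Call a sequence of vectors $\Psi_N$ *admissible* if $U\Psi_N$ converges in $D(\mathcal N^{1/2})$ and both $\|\Psi_N\|_h$ and $\sqrt N\|q_2\Psi_N\|_h$ are bounded. Admissible sequences form a vector space. If $\Phi$ is the limit of $U\Psi_N$, then
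$$\liminf\langle\Psi_N,(H-Ne)\Psi_N\rangle\ge\mathbb H_\varphi(\Phi)+c(\varphi)\|\Phi\|^2. \tag{36}$$
For $\Phi=0$, this follows from (21). Otherwise it follows from (9), (10) and (7), by dropping $S$ and letting $T\uparrow1$.

Suppose the energies of two admissible sequences converge to the finite right sides of (36). Apply (36) to their sum and their difference, and use the parallelogram law. It follows that the energies of the sum and the difference also converge to the right side of (36). By Lemma 8, every vector in the span of the $\Omega_\eta$ is therefore the limit of such a sequence.

This span is a form core for $\mathbb H_\varphi$. Indeed, $\mathbf c-\mathbf C=\sigma(t_\infty-z_\infty)$ is bounded from $D(\mathcal N^{1/2})$ to $\mathcal Q\otimes\mathcal F$. By (30),
$$\|\mathbf C\Phi\|_h^2=\langle\mathbb U^*\Phi,d\Gamma(h')\,\mathbb U^*\Phi\rangle,$$
where $h'\ge1/2$ is the operator of the closed form $\|M^{1/2}u\|_h^2$ on $\varphi^\perp$. So $\mathbb H_\varphi$ is finite exactly on the image under $\mathbb U$ of the form domain of $d\Gamma(h')$, and it is continuous in that form norm.

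The parameters $M^{-1/2}\eta$, with $\eta\in D(h)\cap\varphi^\perp$, make up a form core for $h'$. Their coherent vectors span a form core for $d\Gamma(h')$, since differentiation in the parameter produces all finite symmetric products.

We conclude that $e_2(\varphi)<\infty$. Moreover, for every real $E>e_2(\varphi)$, some normalized sequence condensing on $\varphi$ has $\limsup(\langle H\rangle-Ne)\le E$. By (21), $e_2$ is bounded below on $\mathcal M$. A diagonal argument gives a sequence condensing on $\varphi$ with
$$\limsup(\langle H\rangle-Ne)\le e_2(\varphi). \tag{37}$$

## 7. Proof of Theorem 1

By (21) and (37), $E_N-Ne\to\inf_{\mathcal M}e_2$, which is finite. In particular, Proposition 6 applies to every sequence with energy $Ne+O(1)$.

Suppose such a sequence condenses on $\varphi$. Take $O_N=\beta_NN^{-1}d\Gamma(1-|\varphi\rangle\langle\varphi|)$, with $\beta_N\to\infty$ so slowly that $\langle O_N\rangle\to0$ and $\beta_N=o(\sqrt N)$. By (16), the states $\Psi_N'$ condense on the same $\varphi$. Hence
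$$\liminf(\langle H\rangle-Ne)\ge e_2(\varphi). \tag{38}$$
Together with (37), this proves the second assertion of part 2.

Let $\varphi_j\to\varphi$ in $\mathcal M$, with $e_2(\varphi_j)$ bounded. By (37), there are $N_j\to\infty$ and $N_j$-particle states that condense on $\varphi$ and have energy at most $N_je+e_2(\varphi_j)+1/j$. Then (38) gives $e_2(\varphi)\le\liminf e_2(\varphi_j)$. So $e_2$ is lower semicontinuous and attains its infimum. This proves part 1.

Now let $\Psi_N$ have energy $Ne+O(1)$ and limit measure $\pi$. Let $Y\ge0$ be a bounded $j$-particle operator, and put $y(\varphi)=\langle\varphi^{\otimes j},Y\varphi^{\otimes j}\rangle$. Let $O_N$ be the average of $Y$ over all $j$-tuples of distinct particles. Then $\|[O_N,d\Gamma(b)]\|\le2j\|Y\|$, and Proposition 6 gives
$$\liminf(\langle H\rangle-Ne)+\int y\,d\pi\ge\min_{\mathcal M}(e_2+y).$$
Adding constants removes the restriction $Y\ge0$. The functions $y$ form an algebra that contains the constants and separates the points of $\mathcal M$ modulo phase. By the Stone–Weierstrass theorem, the inequality holds for every continuous phase-invariant real function $y$.

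Choose such functions with $-y\uparrow e_2$. Monotone convergence gives $\liminf(\langle H\rangle-Ne)\ge\int e_2\,d\pi$, which completes part 2. Part 3 follows from parts 1 and 2. ∎

## References

- [BBCO] C. Brennecke, M. Brooks, C. Caraci, J. Oldenburg, *A short proof of Bose–Einstein condensation in the Gross–Pitaevskii regime and beyond*, Ann. Henri Poincaré (2025).
- [BBCOS] G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati, B. Schlein, *The Lee–Huang–Yang energy for a dilute gas of hard spheres: an upper bound*, arXiv:2603.13084.
- [BBCS] C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein, *Bogoliubov theory in the Gross–Pitaevskii limit*, Acta Math. 222 (2019).
- [BCOPS] G. Basti, S. Cenatiempo, A. Olgiati, G. Pasqualetti, B. Schlein, *A second order upper bound for the ground state energy of a hard-sphere gas in the Gross–Pitaevskii regime*, arXiv:2203.11917.
- [BFS] B. Brietzke, S. Fournais, J. P. Solovej, *A simple 2nd order lower bound to the energy of dilute Bose gases*, Commun. Math. Phys. 376 (2020).
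- [BS] M. Brooks, R. Seiringer, *Validity of Bogoliubov's approximation for translation-invariant Bose gases*, arXiv:2111.13864.
- [BSS1] C. Brennecke, B. Schlein, S. Schraven, *Bose–Einstein condensation with optimal rate for trapped bosons in the Gross–Pitaevskii regime*, arXiv:2102.11052.
- [BSS2] C. Brennecke, B. Schlein, S. Schraven, *Bogoliubov theory for trapped bosons in the Gross–Pitaevskii regime*, arXiv:2108.11129.
- [COSS] C. Caraci, A. Olgiati, D. Saint Aubin, B. Schlein, *Third order corrections to the ground state energy of a Bose gas in the Gross–Pitaevskii regime*, arXiv:2311.07433.
- [De] A. Deleporte, *Low-energy spectrum of Toeplitz operators with a miniwell*, arXiv:1610.05902.
- [Dy] F. J. Dyson, *Ground-state energy of a hard-sphere gas*, Phys. Rev. 106 (1957).
- [FS] S. Fournais, J. P. Solovej, *The energy of dilute Bose gases*, Ann. of Math. 192 (2020); part II, Invent. Math. 232 (2023).
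- [JW] P.-E. Jabin, Z. Wang, *Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels*, Invent. Math. 214 (2018).
- [LNSS] M. Lewin, P. T. Nam, S. Serfaty, J. P. Solovej, *Bogoliubov spectrum of interacting Bose gases*, arXiv:1211.2778.
- [LS] E. H. Lieb, R. Seiringer, *Derivation of the Gross–Pitaevskii equation for rotating Bose gases*, Commun. Math. Phys. 264 (2006).
- [LSo] E. H. Lieb, J. P. Solovej, *Ground state energy of the one-component charged Bose gas*, Commun. Math. Phys. 217 (2001).
- [LSY] E. H. Lieb, R. Seiringer, J. Yngvason, *Bosons in a trap: a rigorous derivation of the Gross–Pitaevskii energy functional*, Phys. Rev. A 61 (2000).
- [N] P. T. Nam, *Bogoliubov theory and bosonic atoms*, arXiv:1109.2875.
- [NNRT] P. T. Nam, M. Napiórkowski, J. Ricaud, A. Triay, *Optimal rate of condensation for trapped bosons in the Gross–Pitaevskii regime*, arXiv:2001.04364.
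- [NRS] P. T. Nam, N. Rougerie, R. Seiringer, *Ground states of large bosonic systems: the Gross–Pitaevskii limit revisited*, Anal. PDE 9 (2016).
- [NS] P. T. Nam, R. Seiringer, *Collective excitations of Bose gases in the mean-field regime*, Arch. Ration. Mech. Anal. 215 (2015).
- [NT] P. T. Nam, A. Triay, *Bogoliubov excitation spectrum of trapped Bose gases in the Gross–Pitaevskii regime*, J. Math. Pures Appl. 176 (2023).
- [RT] L. Reichmann, A. Triay, *On the spherical symmetry and finite-range assumptions of the interaction potential in the low energy study of dilute Bose gases*, arXiv:2607.00859.
- [S] R. Seiringer, *Ground state asymptotics of a dilute, rotating gas*, J. Phys. A 36 (2003).
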